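\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Aff}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\KK}{\mathbb K}
\newcommand{\kk}{\mathbf k}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\MM}{\mathcal M}
\newcommand{\CF}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\rv}{rv}
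\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Gal}{Gal}

\title[Duality on the Grothendieck ring]{Duality on the Grothendieck ring of varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bittner's duality involution on the localised Grothendieck ring of varieties rests on resolution of singularities and weak factorisation. We construct it over a field of any characteristic, on the Grothendieck ring modulo universal homeomorphisms.

The construction works over any base variety and lifts Verdier duality.
\end{abstract}

\maketitle

\section{Introduction}

Over an arbitrary field, and without resolution of singularities, this paper
\begin{itemize}
\item Constructs a duality involution on the modified Grothendieck ring of varieties.
\item Extends it to varieties over a base, where it lifts Verdier duality.
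\item Obtains motivic versions of $Rf_*$ and $f^!$, and of Laumon's comparison of $Rf_*$ with $Rf_!$.
\end{itemize}

\subsubsection*{Overview}

The cohomology of a smooth proper variety $X$ of dimension $d$ is its own dual up to a Tate twist. In characteristic zero, Bittner \cite{Bit} lifted this symmetry to the Grothendieck ring: after inverting $\LL=[\Aff^1]$, there is a ring involution sending $[X]$ to $\LL^{-d}[X]$. Her proof needs Hironaka's theorem to see that such $X$ generate the ring, and weak factorisation \cite{AKMW} to find the relations among them. Burke \cite{Bur} has refined the involution to the graded Grothendieck ring, again in characteristic zero.

In characteristic $p$, duality is available after passing to $\ell$-adic cohomology or to motives with $\ZZ[1/p]$-coefficients \cite{Bon}. To our knowledge, its existence on classes of varieties has been open. The difficulty is that a relation among smooth proper varieties can pass through arbitrarily singular ones.

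Hrushovski and Kazhdan \cite{HK} give a second approach in characteristic zero. They attach volumes to definable sets over a valued field, and Forey \cite{For} related these volumes to duality. Their theory assumes residue characteristic zero. We take from it the idea of obtaining the dual of $X$ as a volume, and of computing volumes one variable at a time. We give different proofs, which allow wild ramification.

\subsection{The duality involution}

Let $k$ be a field and $S$ a $k$-variety.

\begin{definition}
The \emph{modified Grothendieck ring} of $S$ is generated by classes $[X]$ of $S$-varieties. The relations are $[X]=[Z]+[X\setminus Z]$ for $Z\subseteq X$ closed, and $[X]=[Y]$ for a universal homeomorphism $X\to Y$ over $S$. Write $\MM_S$ for its localisation at $\LL$.
\end{definition}

This is the ring commonly used for motivic integration in characteristic $p$ \cite{NS,CLNS}. In characteristic zero the second relation follows from the first.

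\begin{theorem}[Theorem~\ref{thm:duality}]\label{intro:absolute}
For every field $k$ there is a ring involution $\DD:\MM_k\to\MM_k$ with $\DD(\LL)=\LL^{-1}$ and
\[
\DD[X]=\LL^{-d}[X]
\]
for every smooth proper $k$-variety $X$ of pure dimension $d$.
\end{theorem}

A morphism $g$ of varieties gives maps $g_!$ and $g^*$ by composition and base change.

\begin{theorem}[Theorem~\ref{thm:duality}, Corollary~\ref{cor:six}]
There are additive involutions $\DD_S:\MM_S\to\MM_S$ which commute with proper pushforward and exterior products, and with smooth pullback up to a power of $\LL$. They lift $\ell$-adic Verdier duality. The maps $g_*=\DD g_!\DD$ and $g^!=\DD g^*\DD$ lift the corresponding operations on sheaves, and $g_*\equiv g_!$ modulo $\LL-1$.
\end{theorem}

In characteristic zero these are Bittner's involutions. In characteristic $p$ our proof needs both the modification and the inversion of $\LL$. We make no claim about the unmodified ring, or about Bittner's presentation by generators and relations.

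The proof has three steps. In Section~\ref{sec:line} we integrate over the affine line of a valued field, using semistable reduction of curves. In Section~\ref{sec:fubini} we show that a definable measure on the line is controlled by its values on points. Fubini's theorem follows, with no need for any geometry of surfaces. The resulting volume defines $\DD$. In Section~\ref{sec:duality} we prove $\DD^2=1$ by finding self-dual generators. These are quotients of smooth varieties by possibly wild group actions, supplied by de Jong's Galois alterations.

\subsection{Conventions}

A variety is a separated scheme of finite type. The ring $\MM_S$ does not change when $k$ is replaced by its perfect closure, so we assume $k$ is perfect.

Fix a sufficiently saturated and homogeneous algebraically closed valued field $\KK$ with an angular component map $\ac$. We take the valuation $v$ nontrivial on $\KK$ and trivial on a subfield $k\subset\KK$. Write $\OO$, $\mm$, $\kk$, $\Gamma$ for the valuation ring, maximal ideal, residue field and value group. Thus $\ac:\KK^\times\to\kk^\times$ is a homomorphism extending the residue map on $\OO^\times$. Put $\rv(x)=(\ac x,v(x))$.

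The open ball of radius $r\in\Gamma$ is $B(c,r)=\{x:v(x-c)>r\}$, and the closed ball is $\{x:v(x-c)\geq r\}$. A larger radius gives a smaller ball. The balls \emph{next to} a finite nonempty set $C\subset\KK$ are the maximal open balls missing $C$. They partition $\KK\setminus C$.

A \emph{base} $A$ consists of $k$ and finitely many elements of $\KK$, $\kk$ and $\Gamma$. Write $At$ for $A$ with a tuple $t$ adjoined. Let $F=F_A$ be the perfect closure of the field generated by $A\cap\KK$, and put $\bar A=A\cup\bar F$. Definable sets may be quotients by definable equivalence relations. Parameter spaces $T$ are always subsets of some $\KK^n\times\kk^a\times\Gamma^b$. A definable set that is invariant under all automorphisms fixing $A$ is $A$-definable.

We use quantifier elimination, which holds here in every characteristic \cite{HH}. It says that an $A$-definable subset of $\KK^n\times\kk^a\times\Gamma^b$ is a Boolean combination of three kinds of conditions, for finitely many $f_i\in F[x_1,\dots,x_n]$:
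\begin{itemize}
\item equations $f_i(x)=0$,
\item polynomial equations in the $\kk$-variables and the $\ac f_i(x)$,
\item linear inequalities in the $\Gamma$-variables and the $v(f_i(x))$.
\end{itemize}
For $n=1$, it follows that the fibre over $x$ is constant on each ball next to some finite $A$-definable set $C\subset\bar F$.

\section{Constructible functions}\label{sec:functions}

This section defines the functions we will integrate. A finite set permuted by wild inertia need not embed definably in any $\kk^N$, so the coefficients must be more general than varieties over the residue field.

\begin{definition}
An $A$-definable set is \emph{residual} if it has an $\bar A$-definable injection into some $\kk^N$. An $A$-definable map $X\to T$ is \emph{residual} if each fibre $X_t$ is residual over $At$.

An \emph{affine line bundle} is a definable map whose fibres carry a definable family of structures of affine line over $\kk$. Such a structure is given by the ratio function $(a,b,c)\mapsto(c-a)/(b-a)$.
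\end{definition}

Residual sets are closed under finite unions, products, definable subsets and definable quotients. The last holds because $\kk$ eliminates imaginaries. The quotient of an affine line by a finite group $H$ of affine maps is canonically an affine line, with coordinate $\prod_{h\in H}z\circ h$.

\begin{definition}
Take the Grothendieck ring of residual maps $X\to T$, under disjoint union and fibre product. Impose $[X]=[X'\times\kk]$ for every affine line bundle $X\to X'$ over $T$, and invert $\LL=[T\times\kk]$. Call the result $\CF_A(T)$, the ring of \emph{constructible functions} on $T$. Write $\CF(A)$ when $T$ is a point.
\end{definition}

The bundle relation is modelled on the one in equivariant Grothendieck rings; see \cite{Har} for wild actions.

A function $\varphi\in\CF_A(T)$ has a value $\varphi(t)\in\CF(At)$ at each $t$. By compactness, $\CF(At)$ is the colimit of the rings $\CF_A(T')$ over the $A$-definable sets $T'\ni t$. By compactness again, $\varphi$ vanishes if all its values do. Likewise, a collection of values comes from a constructible function if it does so on a definable set around each $t$. So we can argue pointwise.

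\begin{lemma}\label{lem:residue}
For a $k$-variety $S$ we have $\CF_k(S(\kk))=\MM_S$.
\end{lemma}

\begin{proof}
The modified Grothendieck ring is the Grothendieck ring of $k$-definable sets over $S(\kk)$ in the pure field $\kk$ \cite{NS}. By quantifier elimination, the valued field adds no new subsets of $\kk^n$.

Let $t\in S(\kk)$, and let $X$ be residual over $kt$. Its injection $\iota_b$ is defined over $t$ and a tuple $b$ from $\bar k$. The finitely many conjugates $b'$ of $b$ over $kt$ have distinct residues. So $\xi\mapsto\{(\res b',\iota_{b'}(\xi))\}_{b'}$ is a $kt$-definable injection of $X$ into the finite subsets of some $\kk^N$. These are coded by symmetric functions. Hence we have added no generators.

An affine line definable over a perfect field $\kappa\subset\kk$ has a coordinate defined over $\bar\kappa$. Its conjugates give a cocycle in the affine group, which is trivial by Hilbert's Theorem 90. Hence we have added no relations.
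\end{proof}

\begin{lemma}\label{lem:product}
\leavevmode
\begin{enumerate}[label=\rm(\arabic*)]
\item If $V$ is residual over $A$, every $A$-definable subset of $V\times\Gamma^b$ is a finite disjoint union of products of $A$-definable sets.
\item Every residual $X\to T\times\Gamma^b$ is a finite disjoint union of sets $V\times_TP$, with $V\to T$ residual and $P\subseteq T\times\Gamma^b$ definable.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an $\bar A$-definable subset of $\kk^N\times\Gamma^b$. By quantifier elimination, its fibres over $\Gamma^b$ take finitely many values. The locus of each value is $A$-definable, since $v(\bar F^\times)$ is the divisible hull of $v(F^\times)$. This proves (1).

For (2), compactness lets us assume $T$ is a point. It also gives an $\bar A$-definable map $X\to\kk^N$ that is injective on each fibre $X_\gamma$. Let $\iota_1,\dots,\iota_m$ be its conjugates over $A$. The images of the $X_\gamma$ under $(\iota_1,\dots,\iota_m)$ take finitely many values, each on an $A$-definable set $P$. Let $V$ be the quotient of $X|_P$ which identifies points where all the $\iota_i$ agree. This relation is $A$-definable, and $X|_P\cong V\times P$.
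\end{proof}

Let $\chi$ be the o-minimal Euler characteristic on subsets of $\Gamma^b$ \cite[Chapter 4]{vdD}. It is $1$ on a point and $-1$ on every open interval, bounded or not. It vanishes on half-open intervals. Define \emph{sums}
\[
\textstyle\sum:\CF_A(T\times\kk^a\times\Gamma^b)\longrightarrow\CF_A(T)
\]
as follows. To sum over $\kk^a$, compose with the projection. To sum over $\Gamma^b$, send $V\times_TP$ to the function $t\mapsto\chi(P_t)[V_t]$.

Apply Lemma~\ref{lem:product}(1) to subsets and to graphs of maps and ratio functions. It shows that each defining relation is constant on the pieces of a partition of $\Gamma^b$, so sums are well defined. They can be taken in any order, by the same lemma and the corresponding property of $\chi$. The lemma also gives
\begin{equation}\label{eq:fibres}
\textstyle\sum_{\Gamma^b}[Q]=m[V]\qquad\text{if $Q\subseteq V\times\Gamma^b$ and $\chi(Q_w)=m$ for all $w\in V$.}
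\end{equation}

\section{Integration on the line}\label{sec:line}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:line}
There are $\CF(A)$-linear maps $\int:\CF_A(\KK)\to\CF(A)$ with these properties.
\begin{enumerate}[label=\rm(\alph*)]
\item They commute with extension of the base. For $\varphi\in\CF_A(T\times\KK)$, the function $t\mapsto\int\varphi(t,x)\,dx$ is constructible.
\item The indicator function of a definable point or closed ball has integral $1$. That of a definable open ball, or of $\KK$, has integral $\LL^{-1}$.
\item They commute with sums over $\kk^a\times\Gamma^b$.
\end{enumerate}
\end{theorem}

A definable ball need not contain a definable point, and (b) includes this case.

To integrate a residual map $X\to\KK$, we cut $X$ into pieces lying over balls and give each the weight $\LL^{-1}$. A piece may be a wild cover of its ball.

\begin{example}
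In characteristic $p$, let $X=\KK$ map to $\KK$ by $y\mapsto y^p-y$. There are $p$ points over $0$. A ball next to $0$ has connected preimage if its radius is negative, and splits into $p$ pieces otherwise. At radius zero the pieces are indexed by $\kk\setminus\mathbb F_p$. The total weight is
\[
p+\LL^{-1}\bigl(-(\LL-1)+(\LL-p)-p(\LL-1)\bigr)=\LL^{-1}.
\]
This agrees with the integral of $1$ in the coordinate $y$.
\end{example}

\begin{definition}
A \emph{trivialisation} of a residual map $X\to\KK$ consists of
\begin{itemize}
\item a torsor $\pi:Y\to U$ under a finite group $G$, with $U\subseteq\Aff^1_F$ dense open, and
\item an $A$-definable map $J:X\times_\KK Y(\KK)\to\kk^N$ that is injective on each $X_{\pi(y)}\times\{y\}$ and equivariant for a permutation action of $G$ on $\kk^N$.
\end{itemize}
Write $V_y\subseteq\kk^N$ for the image of $X_{\pi(y)}\times\{y\}$. Then $X|_U=\{(y,w):w\in V_y\}/G$.
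\end{definition}

Trivialisations exist. By compactness, for all but finitely many $x$, the fibre $X_x$ embeds in some $\kk^n$ by one of finitely many formulas, with parameters among the roots of finitely many polynomials over $F(x)$. Replacing the parameters by $p$-th powers if necessary, we can assume these polynomials are separable. Let $Y$ be given by their splitting field. We get a definable map $j:X\times_\KK Y(\KK)\to\kk^n$ that is injective on fibres, and we put $J(\xi,y)=(j(\xi,gy))_{g\in G}$. We do not require $Y$ to be connected or geometrically connected.

We now use the \emph{discs} and \emph{components} of Appendix~\ref{app:discs}. Call a trivialisation \emph{good} over an open ball $B\subseteq U(\KK)$ if $\pi^{-1}(B)$ is a finite disjoint union of discs, on each of which $V_y$ is constant. For any open or closed ball $B'\subseteq B$, put
\[
X(B')=\{(D,w): D\text{ a component of }\pi^{-1}(B'),\ w\in V_y\text{ for }y\in D\}/G.
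\]
The fibres of the surjection $X|_{B'}\to X(B')$ are the \emph{sheets} over $B'$.

Call a finite nonempty $A$-definable set $C\subset\bar F$ \emph{adapted} if it satisfies the conclusion of Theorem~\ref{thm:discs} and the trivialisation is good over every ball next to $C$. All sufficiently large $C$ are adapted. Indeed, away from finitely many points of each geometric component of $Y$, the set $V_y$ depends only on the values $\rv f_i(y)$ of finitely many functions. These are constant on any disc missing their zeros (Lemma~\ref{lem:discs}(4)).

For adapted $C$, let $X_C$ be the disjoint union of the $X(B)$ over all balls next to $C$. It is $A$-definable because components are canonical. The radius map $X_C\to\Gamma$ is residual. To see this, label the components by points of $\kk^a\times\Gamma^b$ as in Theorem~\ref{thm:discs}. For a fixed radius they form a finite cover of a residual set, so their $\Gamma$-coordinates take finitely many values. Define
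\begin{equation}\label{eq:integral}
I(X,C)=[X|_C]+\LL^{-1}\textstyle\sum_\Gamma[X_C]\qquad\in\CF(A).
\end{equation}

\begin{lemma}\label{lem:subdivide}
Let $C$ be adapted. Let $\BB$ be a finite $A$-definable set of disjoint open balls, each meeting $C$, over which the trivialisation is good. The points and balls inside $\bigcup\BB$ contribute
\[
\LL^{-1}\Bigl[\,\bigsqcup_{B\in\BB}X(B)\Bigr]
\]
to $I(X,C)$.
\end{lemma}

\begin{proof}
We can assume all balls in $\BB$ have the same radius $r_0$. From now on we consider only points and balls inside $\bigcup\BB$. Write $Z$ for the part of $X$ over the points of $C$.

For $r>r_0$, let $a(r)$ be the class of the set of sheets over closed balls of radius $r$ meeting $C$. For $r\geq r_0$, define $b(r)$ in the same way with open balls.

Take a sheet $(D,w)$ over a closed ball of radius $r$. It is divided into sheets over open balls of radius $r$. These correspond to the maximal open subballs of $D$, modulo the stabiliser of $(D,w)$ in $G$. By Lemma~\ref{lem:discs}, they canonically form an affine line. So all the sheets obtained in this way have class $\LL a(r)$. Removing those over balls that meet $C$, we find that the sheets over balls of radius $r$ next to $C$ have class
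\[
\LL a(r)-b(r).
\]

Every component over a ball meeting $C$ meets the finite set $\pi^{-1}(C)$. So $a(r)$ and $b(r)$ are determined by the way the components partition this set. By Lemma~\ref{lem:discs}(3), there are $r_0<r_1<\dots<r_m$ such that $a$ is constant on each of
\[
(r_0,r_1],\ \dots,\ (r_{m-1},r_m],\ (r_m,\infty),
\]
and $b$ is constant on each of
\[
[r_0,r_1),\ \dots,\ [r_{m-1},r_m),\ [r_m,\infty).
\]
For $r>r_m$ the components separate the points of $\pi^{-1}(C)$, so $a(r)=[Z]$. Half-open intervals have $\chi=0$, whence
\[
\textstyle\sum_{r>r_0}a(r)=-[Z],\qquad\sum_{r>r_0}b(r)=-b(r_0).
\]
The contribution is $[Z]+\LL^{-1}(-\LL[Z]+b(r_0))=\LL^{-1}b(r_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Put $\int[X]=I(X,C)$. If $C\subseteq C'$ are both adapted, apply Lemma~\ref{lem:subdivide} to $C'$ and the balls next to $C$ that meet $C'$. This gives $I(X,C)=I(X,C')$.

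Any two torsors are dominated by their fibre product. For large $C$, pulling back a trivialisation does not change the sheets, since components map onto components. So we may compare trivialisations on a common torsor $Y$. Transport any given definable subset, map or ratio function over $\KK$ to the sets $V_y$. By quantifier elimination, it is constant along components once $C$ is large. It follows that $I(X,C)$ is independent of the trivialisation, invariant under isomorphism, and additive.

If $X\to X'$ is an affine line bundle, then so is $X_C\to X'_C$ for large $C$. Its fibre over $(D,w')$ is the affine line over $w'$, modulo the stabiliser of $(D,w')$. If $Z$ is residual over $A$, we can trivialise $\KK\times Z$ by a constant field extension, and then $(X\times Z)_C=X_C\times Z$. Hence $\int$ is well defined and $\CF(A)$-linear.

(a) Adapted data remain adapted over a larger base. Now suppose $X$ depends on $t\in T$. The data at $t$ are the torsor, $J$, $C$, and the charts and labels of Theorem~\ref{thm:discs}. They are given by finitely many formulas, with parameters algebraic over $F_{At}$. The conditions imposed on them are first order. They therefore persist on a definable set around $t$, on which \eqref{eq:integral} defines a constructible function.

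(b) Use $Y=\Aff^1$. The case of a point is immediate. For $\KK$, the set $C=\{0\}$ gives $1-\LL^{-1}(\LL-1)=\LL^{-1}$. For a definable ball $B$, choose an adapted $C$. If $B$ is open, it is either next to $C$ or covered by Lemma~\ref{lem:subdivide}, and the integral is $\LL^{-1}$. If $B$ is closed, it meets $C$. Its maximal open subballs form an affine line. Finitely many of them meet $C$ and the others are next to $C$. By Lemma~\ref{lem:subdivide}, the integral is $\LL^{-1}\LL=1$.

(c) For $X\to\KK\times\kk^a$, choose $C$ so that the map to $\kk^a$ is constant on sheets. The same data are then adapted to every fibre over $\kk^a$, and \eqref{eq:integral} gives the claim.

For $X\to\KK\times\Gamma^b$, Lemma~\ref{lem:product} reduces us to $X=X'\times_\KK P$, with $\chi(P_x)=m$ wherever $X'_x\neq\varnothing$. Summing first gives $m\int[X']$. Choose $C$ adapted to $X'$ so that $P_x$ is constant on the balls next to $C$. It is adapted to every $X_\gamma$. By \eqref{eq:fibres}, integrating first also gives $mI(X',C)$.
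\end{proof}

\section{Fubini's theorem and the volume}\label{sec:fubini}

From here on, we use only the properties listed in Theorem~\ref{thm:line}.

\begin{theorem}\label{thm:fubini}
For every $\varphi\in\CF_A(\KK^2)$,
\[
\iint\varphi\,dx\,dy=\iint\varphi\,dy\,dx.
\]
\end{theorem}

We will view the difference of the two sides as a measure on the $x$-line.

\begin{definition}
A \emph{measure} over $A$ assigns a class $\mu(Z)\in\CF(A')$ to each base $A'\supseteq A$ and each $A'$-definable $Z\subseteq\KK$, subject to three conditions.
\begin{itemize}
\item It is additive and commutes with extension of the base.
\item For a definable family $Z_t$, the function $t\mapsto\mu(Z_t)$ is constructible.
\item For a definable map $f:Z\to\kk^a\times\Gamma^b$, we have $\mu(Z)=\sum_t\mu(f^{-1}(t))$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:measure}
If a measure $\mu$ vanishes on all one-point sets, then $\mu(\KK)=0$.
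\end{proposition}

\begin{proof}
We start with a way to discard parameters.
\begin{enumerate}[label=($*$)]
\item Let $B$ be an $A'$-definable ball or point. If $\alpha\in\CF(A')$ vanishes over $A'x$ for every $x\in B$, then $\alpha=0$.
\end{enumerate}
Indeed, the function $\alpha\cdot1_B$ is zero, and its integral is $\alpha$ or $\LL^{-1}\alpha$.

For a centre $c$, write $B_{u,\rho}=\{x:\rv(x-c)=(u,\rho)\}$. This is an open ball of radius $\rho$. As $\mu(\{c\})=0$, we have
\begin{equation}\label{eq:shells}
\mu(B(c,r))=\sum_{u\in\kk^\times,\ \rho>r}\mu(B_{u,\rho}).
\end{equation}
The same holds for $\KK$, with $\rho$ running over $\Gamma$.

By Lemma~\ref{lem:product}, we can write $\mu(B(c,r))$ as a finite sum of terms $\psi_i(c)1_{P_i}(c,r)$, with $\psi_i\in\CF_A(\KK)$ and $P_i\subseteq\KK\times\Gamma$. Choose a finite nonempty $A$-definable set $C$ such that the fibres of the $P_i$ are constant on balls next to $C$.

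Fix a ball $B_0$ next to $C$, of radius $r_0$. There are $r_0<r_1<\dots<r_m<r_{m+1}=\infty$ and functions $\varphi_j\in\CF_A(\KK)$ with
\[
\mu(B(c,r))=\varphi_j(c)\qquad\text{for $c\in B_0$ and $r_j<r<r_{j+1}$.}
\]
The $r_j$ can be taken definable over $Ac$ for every $c\in B_0$. We claim that every open ball in $B_0$ of radius at least $r_j$ has measure zero, over any base defining it. We use descending induction on $j$, starting from the empty case $j=m+1$.

Let $c\in B_0$ and $r_j<r<r_{j+1}$, and put $e=\mu(B(c,r))$. If $r<\rho<r_{j+1}$ and $x\in B_{u,\rho}$, then after adjoining $x$ we have
\[
\mu(B_{u,\rho})=\mu(B(x,\rho))=\varphi_j(x)=\mu(B(x,r))=e.
\]
By $(*)$, the equality $\mu(B_{u,\rho})=e$ already holds without $x$. For $\rho\geq r_{j+1}$ the measure vanishes by induction. Now \eqref{eq:shells} reads
\[
e=-(\LL-1)e.
\]
So $\LL e=0$, and $e=0$. By $(*)$, all open balls in $B_0$ of radius greater than $r_j$ have measure zero. Those of radius $r_j$ do too, by \eqref{eq:shells} and $(*)$. This proves the claim. In particular, $\mu$ vanishes on every open ball missing $C$.

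Finally, let $B$ be a definable open ball or $\KK$. We show $\mu(B)=0$ by induction on the size of $C\cap B$, which we may assume is positive. Let $B'\subseteq B$ be the smallest closed ball containing $C\cap B$, or $C\cap B$ itself if this is one point. By $(*)$ we may adjoin a point $c\in B'$ to the base. Each ball $B_{u,\rho}\subset B$ for this centre contains fewer points of $C$ than $B$ does. So $\mu(B)=0$ by \eqref{eq:shells}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fubini}]
Put
\[
\mu(Z)=\iint1_Z(x)\varphi\,dx\,dy-\iint1_Z(x)\varphi\,dy\,dx.
\]
This is a measure by Theorem~\ref{thm:line}(a) and (c). For $Z=\{c\}$, both terms equal $\int\varphi(c,y)\,dy$. Apply Proposition~\ref{prop:measure}.
\end{proof}

For an $A$-definable set $Z\subseteq\KK^n$, define
\[
\Vol(Z)=\int\!\cdots\!\int1_Z\qquad\in\CF(A).
\]
The order of integration is irrelevant. Integrating a graph over its target coordinates first shows that it has the same volume as its domain. So $\Vol$ is invariant under definable bijections. In particular, it extends to definable subsets of $X(\KK)$ for any variety $X$, by cutting $X$ into affine pieces.

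The volume is additive, multiplicative and constructible in families. It can be summed along definable maps to $\kk^a$. If all fibres of a definable map $Z\to Z'$ have volume $\LL^m$, then $\Vol(Z)=\LL^m\Vol(Z')$, again by passing to the graph.

\section{Duality}\label{sec:duality}

For a $k$-variety $S$ and $s\in S(\kk)$, the \emph{tube} of $s$ is the set of points of $S(\OO)\subseteq S(\KK)$ reducing to $s$.

\begin{definition}
For an $S$-variety $X$, let $X^s\subseteq X(\KK)$ be the preimage of the tube of $s$. Define
\[
\DD_S[X]=\bigl(s\mapsto\Vol(X^s)\bigr)\qquad\in\CF_k(S(\kk))=\MM_S.
\]
\end{definition}

This is additive in $X$. A universal homeomorphism induces a definable bijection on $\KK$-points, so it preserves the value. Replacing $X$ by $X\times\Aff^1$ multiplies the value by $\Vol(\KK)=\LL^{-1}$. We therefore get an additive map $\DD_S:\MM_S\to\MM_S$ with $\DD_S(\LL\alpha)=\LL^{-1}\DD_S(\alpha)$.

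\begin{theorem}\label{thm:duality}
The maps $\DD_S$ have the following properties.
\begin{enumerate}[label=\rm(\arabic*)]
\item They commute with exterior products. In particular, $\DD_k$ is a ring homomorphism.
\item If $g:S'\to S$ is proper, then $\DD_Sg_!=g_!\DD_{S'}$.
\item If $g:S'\to S$ is smooth of relative dimension $n$, then $\DD_{S'}g^*=\LL^{-n}g^*\DD_S$.
\item If $X$ is smooth over $k$ of pure dimension $d$ and proper over $S$, then $\DD_S[X]=\LL^{-d}[X]$.
\item $\DD_S^2=\mathrm{id}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of {\rm(1)--(4)}]
Part (1) is multiplicativity of the volume. For (2), let $X$ be an $S'$-variety. By the valuative criterion, $X^s$ is the disjoint union of the $X^{s'}$ with $g(s')=s$. Sum over $s'$.

For (3), factor $g$ near $s'$ through an \'etale map to $S\times\Aff^n$. By Hensel's lemma, $(X\times_SS')^{s'}$ is in $s'$-definable bijection with the product of $X^{g(s')}$ and $n$ open balls.

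For (4), part (3) gives $\DD_X(1)=\LL^{-d}$. Push forward using (2).
\end{proof}

It remains to prove (5). We do so by extending (4) to a generating set of quotient varieties.

\subsection{Triangular quotients}

\begin{definition}
Let a finite group $G$ act faithfully on a smooth, connected, quasi-projective $k$-variety $X$. The action is \emph{triangular} if, for every point $x\in X$, the stabiliser of $x$ preserves a full flag in the $\kappa(x)$-vector space $\Omega_X\otimes\kappa(x)$. We then call $X/G$ a \emph{triangular quotient}.
\end{definition}

The stabiliser acts semilinearly here. We need the flag to be defined over $\kappa(x)$, since even an abelian quotient of a vector space can have class different from a power of $\LL$ \cite{EV}. Part (1) of the next lemma is in the spirit of \cite{EV,Har}.

\begin{lemma}\label{lem:bundle}
Let a finite group $H$ act on a quasi-projective $k$-variety $R$. Let $E\to R$ be an equivariant torsor under a line bundle.
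\begin{enumerate}[label=\rm(\arabic*)]
\item $[E/H]=\LL[R/H]$.
\item The fibres of $(E/H)(\OO)\to(R/H)(\OO)$ have volume $1$.
\item If $E$ is an equivariant line bundle, the points in such a fibre that reduce to the zero section form a set of volume $\LL^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be a point of $R/H$ with values in a perfect field, and $R_q$ the reduced fibre of $R$ over it. The fibre of $E/H$ over $q$ is universally homeomorphic to $(E\times_RR_q)/H$. Geometrically this is an affine line modulo a finite group. So it is a form of $\Aff^1$ over a perfect field, and hence is $\Aff^1$. This proves (1).

Quotient maps are finite, so $\OO$-points lift along them. The sets in (2) and (3) are therefore the images of $\OO$ and $\mm$ under a nonconstant polynomial. They are a closed and an open ball, respectively.
\end{proof}

\begin{proposition}\label{prop:selfdual}
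If $X/G$ is a triangular quotient of dimension $d$, then $\DD_{X/G}(1)=\LL^{-d}$.
\end{proposition}

\begin{proof}
We must show that the tube of each $z\in(X/G)(\kk)$ has volume $\LL^{-d}$.

\emph{Reduction to a fixed point.} Let $\kappa$ be the perfect closure of $k(z)$. Lift it to a subfield of $\OO$ containing $k$. Adjoining this lift does not change the coefficient ring, which is $\MM_\kappa$ before and after by Lemma~\ref{lem:residue}. So we may replace $k$ by $\kappa$ and assume $z$ is a rational point.

Choose a closed point $x\in X$ over $z$, with stabiliser $H$ and residue field $K$. Then $K/k$ is Galois with group $H/I$, where $I$ is the inertia group. The group $I$ acts faithfully on $\OO_{X,x}$, because a nontrivial element of $G$ has fixed locus of dimension less than $d$. Replace $(X,G,x)$ by $X_K$, the diagonal action of $H$, and the diagonal point over $x$. By Hensel's lemma, this does not change the tube. Now $X$ is a $K$-variety with a semilinear $H$-action fixing $x\in X(K)$. The space $\mm_x/\mm_x^2$ still has an $H$-stable flag.

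\emph{The tame case.} Suppose the order of $I$ is invertible in $k$. The skew group algebra $K\rtimes H$ is then semisimple, so $\mm_x\to\mm_x/\mm_x^2$ has an equivariant $K$-linear section. It defines an equivariant map from a neighbourhood of $x$ to $T_xX$, \'etale at $x$. So we may assume $X=T_xX$ and $x=0$. The flag exhibits $X$ as a tower of $d$ equivariant line bundles over $\Spec K$. Lemma~\ref{lem:bundle}(3) gives volume $\LL^{-d}$. This case used only the flag and the order of $I$.

\emph{The wild case.} Let $p>0$ be the characteristic. We first show that every nonzero finite-dimensional semilinear representation $E$ of $H$ over $K$ has a stable line, and hence a stable flag.

Let $\Lambda_1,\dots,\Lambda_d$ be the graded pieces of the flag in $\mm_x/\mm_x^2$. Let $P\subseteq I$ be the subgroup acting trivially on all of them. An element of $P$ of order prime to $p$ acts trivially on $\mm_x/\mm_x^2$, and hence on $\OO_{X,x}$. So $P$ is a $p$-group, and $E^P\neq0$. The group $I/P$ is abelian of order prime to $p$, and its characters are generated by those of the $\Lambda_i$. Thus $(E\otimes\Lambda^{-1})^I\neq0$ for some tensor product $\Lambda$ of the $\Lambda_i$. By Galois descent this space has a nonzero $H$-invariant vector, which gives the stable line.

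Now let
\[
W=\Bigl\{(a_h)_{h\in H}:\sum_h a_h=1\Bigr\}\subset\Aff^H_K,
\]
with the semilinear permutation action of $H$, and put $n=\dim W$. A stable flag in its space of translations exhibits $W$ as a tower of equivariant torsors under line bundles. Let $\Theta$ be the set of $\OO$-points of $(X\times_KW)/H$ lying over the tube of $z$. By Lemma~\ref{lem:bundle}(2), $\Theta$ has the same volume as this tube.

On the other hand, $\Theta$ is a disjoint union of tubes indexed by $(W/H)(\kk)$. An element of $I$ of order $p$ fixes no point of $W$, since the coordinates of a fixed vector sum to zero. So the inertia groups along $\{x\}\times W$ are tame. The cotangent spaces there have stable flags, obtained from the two factors. By the tame case, each of these tubes has volume $\LL^{-d-n}$. Lemma~\ref{lem:bundle}(1) now gives
\[
\Vol(\Theta)=[W/H]\,\LL^{-d-n}=\LL^{-d}.\qedhere
\]
\end{proof}

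\subsection{Generators}

We use de Jong's theorem on pluri-nodal Galois alterations \cite[Theorem 5.9]{dJ97} in the following form. Let $V$ be a normal, integral, projective $k$-variety of dimension $d$. There is a finite group $G$ acting on a tower of integral projective varieties
\[
X_d\to X_{d-1}\to\dots\to X_0=\Spec k',
\]
and a $G$-invariant alteration $X_d\to V$ with $k(X_d)^G$ purely inseparable over $k(V)$. Each $X_i\to X_{i-1}$ is a nodal curve with a $G$-stable set of disjoint sections in its smooth locus. Put $Z_0=\varnothing$, and let $Z_i$ be the union of the sections and the preimage of $Z_{i-1}$. Then $X_i\to X_{i-1}$ is smooth over the complement of $Z_{i-1}$.

\begin{proposition}\label{prop:generate}
The $\ZZ[\LL^{\pm1}]$-module $\MM_S$ is generated by the classes of triangular quotients that are proper over $S$.
\end{proposition}

\begin{proof}
Compactify $S$. Any integral $S$-variety is birational to a normal projective variety $V$ mapping to this compactification. We will find a projective triangular quotient $X/G\to V$ that is a universal homeomorphism over a dense open set. Restricting it over $S$ and inducting on dimension then proves the proposition.

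Take a tower as above. The pairs $(X_i,Z_i)$ are log smooth over $k$, and the maps between them are log smooth \cite[Expos\'e VI, 1.9]{ILO}. So $\Omega^{\log}_{X_d}$ has a $G$-stable full flag of subbundles.

Apply functorial monoidal resolution \cite[Expos\'e VIII, 3.4.9]{ILO} and then barycentric subdivision. We get an equivariant log blowup $X\to X_d$ with $X$ smooth. Its boundary has strict normal crossings, and each boundary component is either preserved by a given $g\in G$ or disjoint from its translate. Log blowups are log \'etale, so $\Omega_X^{\log}$ inherits the flag. Replace $G$ by its image in the automorphism group of $X$.

Let $x\in X$ lie on exactly the boundary components $E_1,\dots,E_r$, and put $E=\bigcap E_i$. The stabiliser of $x$ preserves each $E_i$. On fibres at $x$ we have an equivariant exact sequence
\[
0\to\textstyle\bigoplus_i\OO_X(-E_i)|_x\to\Omega_X|_x\to\Omega_E|_x\to0.
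\]
The first term is a sum of stable lines. The last embeds equivariantly in $\Omega^{\log}_X|_x$, so it has a stable flag. Hence the action is triangular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:duality}{\rm(5)}]
Let $X/G$ be a triangular quotient of dimension $d$, proper over $S$. Proposition~\ref{prop:selfdual} and part (2) give
\begin{equation}\label{eq:generators}
\DD_S[X/G]=\LL^{-d}[X/G].
\end{equation}
So the $\ZZ[\LL^{\pm1}]$-linear map $\DD_S^2$ fixes these classes. They generate by Proposition~\ref{prop:generate}.
\end{proof}

Formula \eqref{eq:generators} also determines $\DD_S$, which is therefore independent of the choice of $\KK$ and $\ac$.

\begin{corollary}\label{cor:six}
For a morphism $g$ of $k$-varieties, put $g_*=\DD g_!\DD$ and $g^!=\DD g^*\DD$. These maps are compatible with composition, and $g_*\equiv g_!$ modulo $\LL-1$. For $\ell$ invertible in $k$, the realisation
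\[
\MM_S\to K_0\bigl(D^b_c(S,\QQ_\ell)\bigr),\qquad[f:X\to S]\mapsto[Rf_!\QQ_\ell],
\]
takes $\DD$, $g_*$ and $g^!$ to Verdier duality, $Rg_*$ and $g^!$.
\end{corollary}

\begin{proof}
Compatibility with composition follows from $\DD^2=\mathrm{id}$. By \eqref{eq:generators}, $\DD$ is the identity modulo $\LL-1$. A finite quotient of a smooth variety of dimension $d$ has dualising complex $\QQ_\ell(d)[2d]$, and Verdier duality commutes with proper pushforward. So it agrees with $\DD$ on the generators. The claims about $g_*$ and $g^!$ follow by duality.
\end{proof}

\begin{example}
Let $X$ be smooth and proper of pure dimension $d$. Let $\bigcup E_i$ be a strict normal crossings divisor with complement $U$. Write $E_I$ and $E_I^\circ$ for the closed and open strata, with $E_\varnothing=X$. Dualising $[U]=\sum_I(-1)^{|I|}[E_I]$ gives
\[
\LL^d\,\DD[U]=\sum_I(-\LL)^{|I|}[E_I]=\sum_I(1-\LL)^{|I|}[E_I^\circ].
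\]
So the last sum depends only on $U$, as an element of $\MM_k$. We do not need to connect two compactifications by blowups to see this.
\end{example}

\appendix

\section{Discs in covers of the line}\label{app:discs}

This appendix puts familiar consequences of semistable reduction into the definable form used in Section~\ref{sec:line}. Far more general definability results are in \cite{HL}. Let $\pi:Y\to U$ be a finite \'etale cover of a dense open set $U\subseteq\Aff^1_{\bar F}$, and let $\bar Y$ be the smooth compactification of $Y$.

A \emph{chart} is an \'etale map $e:Y'\to\bar Y$ over $\bar F$, where $Y'\subseteq\Aff^n$ is a closed curve on which the first coordinate $t$ is \'etale. Let $B_1,\dots,B_n$ be open balls, and put $\Delta=Y'(\KK)\cap\prod B_i$. Suppose $e$ is injective on $\Delta$ and $t$ maps $\Delta$ bijectively onto $B_1$. Then we call $e(\Delta)$ a \emph{disc}. We use the coordinate $t$ to speak of balls inside it. Open balls in a disc are discs.

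\begin{theorem}\label{thm:discs}
There are finitely many charts such that the following holds for every sufficiently large finite set $C\subset\bar F$. The set $C$ contains $\Aff^1\setminus U$, and the preimage of each ball next to $C$ is a finite disjoint union of discs for these charts. Moreover, these discs are the fibres of an $\bar F$-definable map
\[
\pi^{-1}(\KK\setminus C)\to\kk^a\times\Gamma^b.
\]
\end{theorem}

We need the basic properties of discs first.

\begin{lemma}\label{lem:discs}
Let $B\subseteq U(\KK)$ be an open ball whose preimage lies in a finite disjoint union of discs in $Y(\KK)$. Let $B'\subseteq B$ be an open or closed ball. The \emph{components} of $\pi^{-1}(B')$ are the maximal balls that it contains.
\begin{enumerate}[label=\rm(\arabic*)]
\item The components partition $\pi^{-1}(B')$. Each maps onto $B'$, and is open or closed according as $B'$ is. They do not depend on the chosen discs or charts. A morphism of covers satisfying the hypothesis maps components onto components.
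\item Let $D$ be a component over a closed ball $B'$. Its maximal open subballs are the components in $D$ over the maximal open subballs of $B'$. They form an affine line over $\kk$. This structure is independent of the chart and is preserved by isomorphisms of covers.
\item Let $y\neq y'$ lie in one component over $B$. There is $r(y,y')\in\Gamma$ such that they lie in one component over a closed ball of radius $r$ in $B$ exactly when $r\leq r(y,y')$. For open balls the condition is $r<r(y,y')$.
\item If a rational function $f$ has no zeros or poles on a disc, then $\rv f$ is constant there.
\end{enumerate}
\end{lemma}

\begin{proof}
For covers, charts and functions of bounded complexity, these are first-order statements in the language of valued fields. The theory of nontrivially valued algebraically closed fields is complete once the characteristic and residue characteristic are fixed. So we may check the statements over a complete field of rank one.

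The inequalities defining $\Delta$ cut out an open subset of the Berkovich curve of $Y'$. By model completeness, $e$ and $t$ stay injective on it over every valued extension, and $t$ stays surjective. They are \'etale, so they identify it with an open subset of $\bar Y^{\mathrm{an}}$ and with an analytic open disc \cite[\S3.4]{Ber}.

Thus $\pi$ is given on each disc by a nonconstant power series. By the theory of Newton polygons, it maps balls onto balls of the same kind, and the connected components of $\pi^{-1}(B')^{\mathrm{an}}$ are balls of the same kind as $B'$. These are the components of the statement. They are finite over $B'$, which proves (1).

A finite map of closed discs reduces to a finite map of affine lines, and an isomorphism reduces to an affine map. This proves (2). For (3), take the smallest closed ball containing $y$ and $y'$, and let $r(y,y')$ be the radius of its image. For (4), a unit on an open disc is a constant times $1+h$ with $|h|<1$ everywhere.
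\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discs}]
Mark a finite set $\Sigma\subset\bar Y(\bar F)$ containing $\bar Y\setminus Y$, so that each connected component is stable. The moduli stack of stable pointed curves is proper \cite{Knu}, so there is a stable model over the valuation ring $R$ of $\bar F$. Cover its special fibre by finitely many affine \'etale neighbourhoods of the following kinds. At a smooth point, the neighbourhood is \'etale over $\Spec R[t]$, with any marked section given by $t=0$. At a node, it is \'etale over $\Spec R[t,u]/(tu-a)$ with $a\neq0$. Their generic fibres, embedded by generators over $R$, are our charts.

By Hensel's lemma, the $\KK$-points reducing to a given unmarked smooth $\kk$-point form a disc. Those reducing to a node or a marked point, with $\Sigma$ removed, are partitioned into discs by $\rv t$. So $\bar Y(\KK)\setminus\Sigma$ is partitioned into discs. They are the fibres of an $\bar F$-definable map $\lambda$ to some $\kk^a\times\Gamma^b$, which records the reduction and, where needed, $\rv t$.

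Take $C$ containing $\Aff^1\setminus U$ and $\pi(\Sigma\cap Y)$. By quantifier elimination, for large $C$ the finite set $\lambda(\pi^{-1}(x))$ is constant on each ball $B$ next to $C$. So $\pi^{-1}(B)$ lies in finitely many discs of the partition. By Lemma~\ref{lem:discs}(1), it is a finite disjoint union of discs.

It remains to label them. Let $D$ be a disc of the partition. An open ball in $D$ missing $\pi^{-1}(C)$ maps into a single ball next to $C$, by Lemma~\ref{lem:discs}(4) applied to the functions $\pi-c$. So the components in $D$ are exactly the maximal open balls of $D$ missing $\pi^{-1}(C)$. Only finitely many $D$ meet $\pi^{-1}(C)$. On each of these, append to $\lambda$ the functions $\rv(t-t(y))$ for $y\in D\cap\pi^{-1}(C)$. These are $\bar F$-definable and separate the components.
\end{proof}

\end{document}
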